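\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,text={6.5in,9in}]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\dist}{dist}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{A Subpolynomial Approximation for Fire Containment in General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how many firefighters per time step are needed to keep a fire away from a given set of vertices in Hartnell's model. For arbitrary undirected graphs on $n$ vertices, we approximate this number in polynomial time within a factor of $\exp(O(\sqrt{\log n\log\log n}))$, which is $n^{o(1)}$. The best previous ratio was the $O(\sqrt n)$ of Anshelevich, Chakrabarty, Hate, and Swamy [2009]. With a similar factor of extra firefighters, we also bring the number of burnt vertices within $1+\varepsilon$ of the minimum. The algorithm rounds a lifted form of the integer program of Develin and Hartke, whose ordinary linear relaxation we show to be off by a polynomial factor. Finally, we prove that on every infinite graph of polynomial growth, the lifted programs determine exactly the exponent of the number of firefighters needed to contain all finite outbreaks.
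\end{abstract}

\section{Introduction}

In the firefighter problem of Hartnell~\cite{Hartnell}, a set $S$ of vertices of a graph $G$ catches fire at time $0$. In each later time step a limited number of unburnt vertices are defended, after which every undefended neighbor of a burning vertex catches fire. Both states are permanent. There are two basic questions: how many firefighters per time step are needed to stop the fire, and how few vertices can be allowed to burn with a given number of firefighters. Read as a model of an epidemic, the first question asks for the least rate of vaccination that protects a population.

On infinite graphs, the known answers rely on symmetry. Develin and Hartke~\cite{DH} showed that no constant number of firefighters contains all finite outbreaks in the grid of dimension $d\geq3$, and conjectured that $o(t^{d-2})$ firefighters at time $t$ do not suffice either. Amir, Baldasso, and Kozma~\cite{ABK} proved this for all Cayley graphs with growth of degree $d$, matching an upper bound of Dyer, Mart\'inez-Pedroza, and Thorne~\cite{DMT}. Without symmetry, growth does not determine the answer. Develin and Hartke closed their paper by asking for the number of firefighters that other infinite graphs require.

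On finite graphs the question is known as \emph{Resource Minimization for Fire Containment}: given $G$, $S$, and a set $\Gamma$ of vertices, find the least number of firefighters per time step that keeps all of $\Gamma$ from burning. King and MacGillivray~\cite{KM} showed that even on trees it is NP-hard to decide whether one firefighter is enough. For trees, Chalermsook and Chuzhoy~\cite{CC} obtained an approximation ratio of $O(\log^*n)$, Adjiashvili, Baggio, and Zenklusen~\cite{ABZ} a ratio of $12$, and Blauth, N\"obel, and Zenklusen~\cite{BNZ} the optimal ratio $2$. Directed layered graphs admit a ratio of $O(\log n)$~\cite{ACHS,CC}. In both classes, the time at which the fire can reach a vertex is known in advance. In a general graph the firefighters can gain time by forcing the fire onto detours, and the best known ratio has remained the $O(\sqrt n)$ of Anshelevich, Chakrabarty, Hate, and Swamy~\cite{ACHS}. Lee~\cite{Lee} ruled out a constant ratio for undirected graphs, assuming a variant of the Unique Games Conjecture.

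We give a deterministic polynomial-time algorithm with ratio
\[
\exp\bigl(O(\sqrt{\log n\log\log n})\bigr)=n^{o(1)}
\]
for all undirected graphs (Corollary~\ref{cor:budget}). The same method addresses the second question. If $f$ firefighters per time step can limit the damage to $b$ burnt vertices, we find a strategy that uses $n^{o(1)}f/\varepsilon$ firefighters per time step and lets at most $(1+\varepsilon)b$ vertices burn (Corollary~\ref{cor:burnt}). Without extra firefighters, the number of saved vertices is NP-hard to approximate within $n^{1-\varepsilon}$~\cite{ACHS}.

Section~\ref{sec:fractional} shows that the linear relaxation of the integer program in~\cite{DH} can be wrong by a factor of $\Omega(n^{1/6})$, and replaces it with a stronger program. Section~\ref{sec:cutting} contains the main rounding argument, and section~\ref{sec:finite} uses it to build strategies. The loss in our rounding at time $t$ depends only on $t$ and on the number of vertices within distance $2t$ of the outbreak. This lets us show in section~\ref{sec:infinite} that linear programming determines the exponent of the containment rate of every graph of polynomial growth, with no symmetry assumed.

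We use the following terminology. All graphs are undirected. A \emph{schedule} allows $f(t)$ firefighters in time step $t\geq1$, and its \emph{total} is $g(t)=f(1)+\cdots+f(t)$. Within a time step, the firefighters are placed before the fire spreads. A vertex is \emph{saved} if it never burns, and an outbreak is \emph{contained} if only finitely many vertices burn. The length of a path is its number of edges, and $N(t)$ denotes the number of vertices within distance $t$ of $S$.

\section{Fractional Strategies}\label{sec:fractional}

Develin and Hartke~\cite{DH} describe a strategy by variables $b_{v,t}$ and $d_{v,t}$ that indicate whether $v$ is burnt, or defended, by time $t$. These are nondecreasing in $t$. Initially $d_{v,0}=0$, and $b_{v,0}$ is the indicator of $S$. For $t\geq1$ and adjacent vertices $u$ and $v$, the constraints are
\begin{equation}\label{eq:plain}
b_{v,t}+d_{v,t}\geq b_{u,t-1},\qquad b_{v,t}+d_{v,t}\leq1,\qquad \sum_w(d_{w,t}-d_{w,t-1})\leq f.
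\end{equation}
To save $\Gamma$ we add $b_{v,t}=0$ for $v\in\Gamma$. We first show that it is not enough to let these variables range over $[0,1]$. The example is in the spirit of the integrality gaps for length-bounded cuts in~\cite{Baier}.

\begin{theorem}\label{thm:gap}
There are arbitrarily large instances on $n$ vertices for which the linear relaxation of \eqref{eq:plain} is feasible with $f=2$, although $\Omega(n^{1/6})$ firefighters per time step are needed to save $\Gamma$.
\end{theorem}

\begin{proof}
Let $h$ be a positive even integer, and put $m=h^2$ and $M=mh/2$. Let $J_0=S=\{s\}$, let $J_1,\ldots,J_m$ be sets of $M$ vertices, and let $\Gamma=J_m$. We connect $J_{i-1}$ to $J_i$ in two ways. The $i$th \emph{shortcut} is a set of $m$ vertices completely joined to both. The $i$th \emph{detour} is a sequence of $h$ sets of $M$ vertices leading from $J_{i-1}$ to $J_i$, with consecutive sets completely joined. Then $n=O(h^6)$.

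Suppose that at most $h/8$ firefighters are used per time step. By time $3m$ they have defended at most $3mh/8<M$ vertices. So they have filled none of the sets of size $M$, and at most $3h/8$ of the shortcuts. Hence some path from $s$ to $\Gamma$ of length at most $2m+(3h/8)(h-1)\leq3m$ has no vertex defended by time $3m$, and its last vertex burns.

For the fractional solution, give weight $4/m$ to each vertex in the last $m/2$ shortcuts, and weight $0$ to all other vertices. The total weight is $2m$. In the first $m$ time steps, raise $d_{v,t}$ to the weight of $v$. The vertices of positive weight are at distance more than $m$ from $s$, so this is finished before the fire can reach them. In the next $mh/4$ time steps, defend $\Gamma$ completely. For $v\notin\Gamma$, let $b_{v,t}$ be the maximum of $0$ and the numbers $1-\mathrm{weight}(Q)$, where $Q$ ranges over the walks from $s$ to $v$ of length at most $t$ that avoid $\Gamma$. The constraints at vertices outside $\Gamma$ then hold.

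If $v\in\Gamma$ has a neighbor $u$ with $b_{u,t-1}>0$, then there is a walk from $s$ to $v$ of length at most $t$ and weight less than $1$. This walk meets fewer than $m/4$ of the weighted shortcuts, so it crosses at least $m/4$ detours. Thus $t\geq2m+(h-1)m/4\geq m+mh/4$, and $d_{v,t}=1$, as required.
\end{proof}

This fractional solution gains a long delay by spreading a little weight over many shortcuts, although closing any one shortcut delays the fire only slightly. To detect this, the relaxation must be able to compare the burning times of two vertices and to apply the triangle inequality to such comparisons. We therefore lift it in the manner of Sherali and Adams~\cite{SA}.

\begin{definition}
Let $V$ be a finite set of vertices and $\Sigma$ a finite set of states. A \emph{local system} assigns a probability distribution $\mu_U$ on $\Sigma^U$ to each nonempty $U\subseteq V$ with $|U|\leq3$, so that $\mu_{U'}$ is the marginal of $\mu_U$ whenever $U'\subseteq U$. We write $\Pr$ and $\E$ for probabilities and expectations that involve the states of at most three vertices.
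\end{definition}

No distribution on all of $\Sigma^V$ is assumed to exist. Each probabilistic step below involves at most three vertices.

\begin{definition}\label{def:fractional}
Let $G$ be a finite graph with outbreak $S$, and let $g$ be the total of a schedule. A \emph{fractional strategy} for this schedule, with horizon $T$, is a local system in which the state of $v$ is a pair $(B_v,D_v)$. The burning time $B_v$ lies in $\{0,\ldots,T,\infty\}$, the defense time $D_v$ lies in $\{1,\ldots,T,\infty\}$, and at least one of them is infinite. We require that
\begin{enumerate}
\item $B_v=0$ with probability one for every $v\in S$;
\item $\min(B_v,D_v)\leq B_u+1$ with probability one whenever $u$ and $v$ are adjacent;
\item $\sum_v\Pr[D_v\leq t]\leq g(t)$ for every $t\geq1$.
\end{enumerate}
\end{definition}

If $G$ has $n$ vertices, then no vertex catches fire after time $n-1$. So every ordinary strategy gives a fractional strategy with horizon $n$, in which all the distributions are point masses. Condition~3 need only be checked for $t\leq T$. The fractional strategies with horizon $n$ are thus the solutions of a linear program with $O(n^6)$ variables and polynomially many constraints.

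\section{Cutting Short Paths}\label{sec:cutting}

In this section we set aside the order in which vertices are defended. We fix a graph $G=(V,E)$ on $n$ vertices and a local system in which the state of each vertex $v$ determines an integer $\phi_v$ and a bit $\delta_v$. The reader may think of $\phi_v$ as a burning time, and of $\delta_v=1$ as saying that $v$ is defended. We assume that for every edge $uv$, with probability one,
\begin{equation}\label{eq:lipschitz}
\delta_u=\delta_v=0\quad\text{implies}\quad|\phi_u-\phi_v|\leq1.
\end{equation}
We write
\[
x_v=\Pr[\delta_v=1],\qquad X=\sum_vx_v,\qquad\Delta(u,v)=|\phi_u-\phi_v|,\qquad\Lambda=2+\lceil\log_2n\rceil.
\]
Our goal is a set $F$, not much larger than $X$, such that $\Delta(u,v)$ is unlikely to be much larger than the distance from $u$ to $v$ in $G-F$.

\begin{definition}\label{def:good}
Let $0<p\leq1$ and $\alpha\geq1$. A set $F\subseteq V$ is \emph{$(p,\alpha)$-good} if $x_v\leq p$ for every $v\notin F$, and
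\[
\Pr[\Delta(u,v)>\alpha\tau]\leq p
\]
whenever $u$ and $v$ are the ends of a path of length $\tau\geq1$ in $G-F$.
\end{definition}

The set $V$ is $(p,1)$-good for every $p$. We start from $V$ with a very small $p$ and thin it in rounds. Each round multiplies $p$ by a large number $K$ and divides the size of the set by nearly $K$. The main point is that a round essentially \emph{adds} $K$ to $\alpha$, instead of multiplying $\alpha$ by $K$.

We need a family of metrics on $V$. For $0<P\leq1$ and a nonnegative random variable $Z$ taking finitely many values, let
\[
\|Z\|_P=\min_{a\geq0}\Bigl(a+\frac1P\,\E\max(Z-a,0)\Bigr).
\]
This is the average of $Z$ over the fraction $P$ of outcomes on which it is largest, known as the conditional value-at-risk~\cite{RU}. It depends only on the distribution of $Z$. We use three properties.
\begin{enumerate}
\item[(a)] If $Z\leq Z_1+Z_2$, then $\|Z\|_P\leq\|Z_1\|_P+\|Z_2\|_P$.
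\item[(b)] If $Z\leq H$ and $\Pr[Z>a]\leq p$ for some $a\geq0$, then $\|Z\|_P\leq a+Hp/P$.
\item[(c)] If $\Pr[Z\geq H]\geq P$, then $\|Z\|_P\geq H$.
\end{enumerate}
For (a), take $a$ to be the sum of the minimizers for $Z_1$ and $Z_2$. Property (b) is immediate. For (c), the expression being minimized is at least $a+\max(H-a,0)$.

For $H>0$, define
\[
z_{P,H}(u,v)=\frac1H\,\bigl\|\min(\Delta(u,v),H)\bigr\|_P.
\]
Applying (a) to the joint distribution of three vertices shows that $z_{P,H}$ is a pseudometric on $V$. By (b) and \eqref{eq:lipschitz},
\begin{equation}\label{eq:edge}
z_{P,H}(u,v)\leq\frac1H+\frac{x_u+x_v}{P}\qquad\text{for every edge }uv,
\end{equation}
and by (c),
\begin{equation}\label{eq:tail}
z_{P,H}(u,v)<1\quad\text{implies}\quad\Pr[\Delta(u,v)\geq H]<P.
\end{equation}
Metrics that mix path length with a second quantity are also used in the hop-constrained embeddings of Haeupler, Hershkowitz, and Zuzic~\cite{HHZ}.

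The first lemma says that the factor $\alpha$ of a $(p,\alpha)$-good set almost disappears when we measure at a level $P$ much larger than $p$.

\begin{lemma}\label{lem:average}
Let $F$ be $(p,\alpha)$-good, and let $u$ and $v$ be the ends of a path of length $\tau\geq1$ in $G-F$. For all $0<P\leq1$ and $H>0$,
\[
z_{P,H}(u,v)\leq\frac{\tau}{H}\Bigl(1+\frac{p\alpha\Lambda}{P}\Bigr)+\frac pP.
\]
\end{lemma}

\begin{proof}
For a path $Q$ of length $\tau\geq1$ in $G-F$ with ends $u$ and $v$, let $Z_Q=\min(\Delta(u,v),\alpha\tau)$, and let $I_Q$ be the indicator of the event $\Delta(u,v)>\alpha\tau$. This event has probability at most $p$. We prove by induction on $\tau$ that
\begin{equation}\label{eq:induction}
\|Z_Q\|_P\leq\tau\Bigl(1+\bigl(2+\lceil\log_2\tau\rceil\bigr)\frac{p\alpha}{P}\Bigr).
\end{equation}
If $\tau=1$, then $Z_Q\leq\alpha$ and $\Pr[Z_Q>1]\leq x_u+x_v\leq2p$, so \eqref{eq:induction} follows from (b).

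If $\tau\geq2$, split $Q$ at a vertex $w$ into paths $Q_1$ and $Q_2$ of lengths $\tau_1=\lceil\tau/2\rceil$ and $\tau_2=\lfloor\tau/2\rfloor$. In the joint distribution of $u$, $w$, and $v$ we have
\[
Z_Q\leq Z_{Q_1}+Z_{Q_2}+\alpha\tau_2I_{Q_1}+\alpha\tau_1I_{Q_2}.
\]
Indeed, if both indicators vanish, this follows from the triangle inequality for $\Delta$. If either is $1$, the right side is at least $\alpha\tau$. By (a) and (b),
\[
\|Z_Q\|_P\leq\|Z_{Q_1}\|_P+\|Z_{Q_2}\|_P+\frac{\alpha\tau p}{P}.
\]
Since $\lceil\log_2\tau_i\rceil\leq\lceil\log_2\tau\rceil-1$ for $i=1,2$, this proves \eqref{eq:induction}.

Finally, $\min(\Delta(u,v),H)\leq Z_Q+HI_Q$. The lemma follows from (a), (b), \eqref{eq:induction}, and $\tau<n$.
\end{proof}

Next is the standard ball-growing lemma~\cite{Awerbuch,LR}, in the form that we need.

\begin{lemma}\label{lem:balls}
Let $z$ be a pseudometric on a set $F\subseteq V$, let $R\geq\Lambda$ be an integer, and put $\rho=1/(4R)$. We can find a set $U\subseteq F$ with $|U|\leq2\Lambda|F|/R$ and a partition of $F\setminus U$ into clusters of diameter less than $1/2$, such that points in different clusters are at distance more than $\rho$.
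\end{lemma}

\begin{proof}
Choose a point of $F$, and let $Y_i$ be the set of points of $F$ within distance $i\rho$ of it. Since $|Y_0|\geq1$ and $|Y_R|\leq n$, some $i<R$ has $|Y_{i+1}|\leq n^{1/R}|Y_i|$. Make $Y_i$ a cluster, put $Y_{i+1}\setminus Y_i$ into $U$, and repeat with $F\setminus Y_{i+1}$ in place of $F$. Each cluster has diameter at most $2(R-1)\rho<1/2$ and is at distance more than $\rho$ from all later clusters. Since $\ln n\leq\Lambda\leq R$, we have $|U|\leq(n^{1/R}-1)|F|\leq2\Lambda|F|/R$.
\end{proof}

We can now carry out one round of thinning. Ball growing is applied only to the vertices of $F$. A short path may then pass through many of the discarded vertices, but by Lemma~\ref{lem:average} it cannot get from one cluster to another.

\begin{lemma}\label{lem:thin}
Let $m$ be a positive integer and $K=56m\Lambda^2$. If $F$ is $(p,\alpha)$-good and $Kp\leq1$, then we can find a $(Kp,\,K+\alpha\Lambda)$-good set $F'\subseteq F$ with
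\[
|F'|\leq\frac{|F|}{m}+\frac Xp.
\]
\end{lemma}

\begin{proof}
Put $P=Kp$, $\alpha'=K+\alpha\Lambda$, and $R=2m\Lambda^2$, so that $\rho=1/(4R)=7/K$. For each integer $0\leq i<\Lambda$, let $H_i=2^i\alpha'$, and apply Lemma~\ref{lem:balls} to $F$ with the pseudometric $z_{P,H_i}$. This gives a set $U_i$ of size at most $|F|/(m\Lambda)$. Let
\[
F'=\{v\in F:x_v>p\}\cup U_0\cup\cdots\cup U_{\Lambda-1}.
\]
The bound on $|F'|$ holds, and every vertex outside $F'$ has $x_v\leq p\leq P$.

Let $Q$ be a path of length $\tau\geq1$ in $G-F'$ with ends $u$ and $v$. Choose $i$ with $2^i\leq\tau<2^{i+1}$, and write $H=H_i$ and $z=z_{P,H}$. Note that $\tau/H<2/\alpha'$.

We claim that if a subpath of $Q$ has no interior vertex in $F$, then its ends are at $z$-distance at most $\rho$. Let $\sigma\leq\tau$ be its length. By \eqref{eq:edge}, its first and last edges each have $z$-length at most $1/H+2/K$. If $\sigma\geq3$, the rest of the subpath lies in $G-F$, and we bound the distance between its ends by Lemma~\ref{lem:average}. In all cases the total is at most
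\[
\frac{\sigma}{H}\Bigl(1+\frac{\alpha\Lambda}{K}\Bigr)+\frac5K
=\frac{\sigma}{H}\cdot\frac{\alpha'}{K}+\frac5K\leq\frac7K=\rho,
\]
which proves the claim.

If $Q$ avoids $F$, the claim gives $z(u,v)\leq\rho<1$. Otherwise, let $w_1,\ldots,w_r$ be the vertices of $F$ on $Q$, in order from $u$ to $v$. None of them lies in $U_i$, and consecutive ones are at distance at most $\rho$. Hence they all lie in one cluster, and
\[
z(u,v)\leq z(u,w_1)+z(w_1,w_r)+z(w_r,v)<\rho+\tfrac12+\rho\leq1.
\]
In both cases \eqref{eq:tail} gives $\Pr[\Delta(u,v)\geq H]<P$. Since $H\leq\alpha'\tau$, the set $F'$ is $(P,\alpha')$-good.
\end{proof}

Repeating Lemma~\ref{lem:thin} gives the main result of this section. From now on, let
\[
\beta(n)=\exp\bigl(C\sqrt{\ln(n+2)\,\ln\ln(n+2)}\bigr),
\]
where $C$ is a sufficiently large absolute constant. This function is increasing, and $\beta(n)=n^{o(1)}$.

\begin{theorem}\label{thm:cut}
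Given a local system satisfying \eqref{eq:lipschitz} and a rational number $0<P\leq1$, we can find in polynomial time a set $F\subseteq V$ with $|F|\leq\beta(n)X/P$ such that $x_v\leq P$ for every $v\notin F$, and
\[
\Pr\bigl[\Delta(u,v)>2\dist_{G-F}(u,v)\bigr]<P
\]
for all $u$ and $v$ in the same component of $G-F$.
\end{theorem}

\begin{proof}
Let $k$ be a positive integer, to be chosen below. Put $m=\lceil(2n)^{1/k}\rceil$, $\gamma=56\Lambda^2$, and $K=\gamma m$. Define
\[
p_k=\frac{P}{8K\Lambda^{k+1}},\qquad p_j=K^{j-k}p_k,\qquad\alpha_0=1,\qquad\alpha_{j+1}=K+\Lambda\alpha_j.
\]
Since $\Lambda\geq2$, we have $\alpha_k\leq2K\Lambda^k$. The set $F_0=V$ is $(p_0,\alpha_0)$-good. Applying Lemma~\ref{lem:thin} $k$ times gives $(p_j,\alpha_j)$-good sets $F_j$ with $|F_{j+1}|\leq|F_j|/m+X/p_j$. We take $F=F_k$.

Every $v\notin F$ has $x_v\leq p_k\leq P$. Suppose that $\dist_{G-F}(u,v)=\tau$ is finite. If $\tau=0$, there is nothing to prove. Otherwise, since $p_k\alpha_k\Lambda\leq P/4$, Lemma~\ref{lem:average} gives
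\[
z_{P,2\tau}(u,v)\leq\frac12\cdot\frac54+\frac14<1.
\]
So $\Pr[\Delta(u,v)\geq2\tau]<P$ by \eqref{eq:tail}.

It remains to bound the size of $F$. We have
\[
|F|\leq\frac{n}{m^k}+\sum_{j=0}^{k-1}\frac{X}{p_j\,m^{k-1-j}}
=\frac{n}{m^k}+\frac{KX}{p_k}\sum_{i=0}^{k-1}\gamma^i
\leq\frac12+\frac{K\gamma^kX}{p_k}.
\]
As $|F|$ is an integer, it is at most twice the last term. Thus
\[
|F|\leq16K^2\gamma^k\Lambda^{k+1}\,\frac XP\leq(2n)^{2/k}\Lambda^{O(k)}\,\frac XP.
\]
Choosing $k=\bigl\lceil\sqrt{\ln(n+2)/\ln\ln(n+2)}\,\bigr\rceil$ makes the coefficient of $X/P$ at most $\beta(n)$.

The minimum defining $\|Z\|_P$ is attained at $0$ or at one of the values of $Z$, so all the pseudometrics can be computed in polynomial time. The algorithm consists of $k\Lambda$ applications of Lemma~\ref{lem:balls}.
\end{proof}

\section{Finite Graphs}\label{sec:finite}

We now bring back the order of events. A vertex can be defended only if the fire has not reached it, and this depends on the earlier choices. We divide time into intervals of doubling length, as is done for trees in~\cite{ABZ}, and apply Theorem~\ref{thm:cut} once for each interval. The fractional strategy specifies in advance a set of vertices that will still be unburnt when an interval begins. The firefighters for that interval are placed inside this set, and they keep the next such set unburnt until the interval ends.

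\begin{theorem}\label{thm:main}
Let $G$ be a graph on $n$ vertices with outbreak $S$, and let $0<\varepsilon\leq1$ be rational. Suppose that we are given a fractional strategy for a schedule with total $g$. Let $f'$ be any schedule whose total satisfies
\begin{equation}\label{eq:budget}
g'(t)\geq\frac2\varepsilon\,(\log_28t)^3\,\beta\bigl(N(2t)\bigr)\,g(4t)\qquad\text{for }1\leq t\leq n.
\end{equation}
Then we can find in polynomial time a strategy with schedule $f'$ that saves every vertex $v$ with $\Pr[B_v=\infty]\geq\varepsilon$.
\end{theorem}

\begin{proof}
Let $L=\lceil\log_2n\rceil+1$. For $i\geq0$, put
\[
q_i=\frac{\varepsilon i}{i+1},\qquad P_i=\frac{q_{i+1}-q_i}{2}=\frac{\varepsilon}{2(i+1)(i+2)},\qquad s_i=\lceil2^{i-1}\rceil,
\]
and let
\[
A_i=\{v:\Pr[B_v\geq2^i]>q_i\}.
\]
Then $A_0\supseteq A_1\supseteq\cdots$, and $A_0$ is disjoint from $S$. Every vertex with $\Pr[B_v=\infty]\geq\varepsilon$ lies in all the sets $A_i$.

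Fix $i$ with $0\leq i<L$. Let $G_i$ be the subgraph induced by the vertices within distance $2^i$ of $S$. Put $\phi_v=\min(B_v,2^{i+1})$, and let $\delta_v$ be the indicator of the event $D_v\leq2^{i+1}$. For adjacent $u$ and $v$, with probability one,
\begin{equation}\label{eq:onesided}
\delta_v=0\quad\text{implies}\quad\phi_v\leq\phi_u+1.
\end{equation}
This is trivial if $B_u\geq2^{i+1}$. Otherwise $B_u+1\leq2^{i+1}<D_v$, and it follows from condition~2 of Definition~\ref{def:fractional}. In particular \eqref{eq:lipschitz} holds. By condition~3 we have $X\leq g(2^{i+1})$. Let $F_i$ be the set given by Theorem~\ref{thm:cut} for $G_i$ with $P=P_i$, and let $W_i=F_i\cap A_i$.

The strategy lists the vertices of $W_0,W_1,\ldots,W_{L-1}$ in this order. In each time step it defends as many further vertices of the list as $f'$ allows, skipping any that are already burnt or defended.

We check that the list is processed quickly enough. Fix $i<L$ and put $t=s_i$, so that $t\leq n$. For $j\leq i$ we have $2^j\leq2t$ and $j+2\leq\log_28t$. Hence
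\[
|W_j|\leq\frac{\beta(N(2^j))\,g(2^{j+1})}{P_j}\leq\frac2\varepsilon\,(\log_28t)^2\,\beta\bigl(N(2t)\bigr)\,g(4t).
\]
There are at most $\log_28t$ such indices $j$, so \eqref{eq:budget} gives $|W_0|+\cdots+|W_i|\leq g'(s_i)$. Thus every vertex of $W_i$ has its turn in time step $s_i$ or earlier.

We claim that for $0\leq i\leq L$, no vertex of $A_i$ catches fire before time $s_i$. For $i=0$ this holds because $s_0=1$ and $A_0\cap S=\emptyset$. Assume it for some $i<L$. Then each vertex of $W_i$ is unburnt when its turn comes, so it is defended and never burns.

Suppose that some $v\in A_{i+1}$ catches fire at a time $t<s_{i+1}=2^i$. There is a path $v_0,\ldots,v_t=v$ with $v_0\in S$ such that $v_j$ catches fire at time $j$. This path lies in $G_i$. Let $u$ be its last vertex outside $A_i$, and let $w$ be the next vertex. These exist because $v_0\notin A_i$ and $v\in A_i$. All the vertices from $w$ to $v$ lie in $A_i$ and burn, so none of them lies in $F_i$. By the inductive hypothesis, $w$ catches fire no earlier than time $s_i\geq2^{i-1}$. Therefore
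\begin{equation}\label{eq:close}
\dist_{G_i-F_i}(w,v)<2^{i-1}.
\end{equation}

On the other hand, with $\phi$ and $\delta$ as defined for the index $i$, we have $\Pr[\phi_u\geq2^i]\leq q_i$ since $u\notin A_i$, and $\Pr[\delta_w=1]\leq P_i$ since $w\notin F_i$. By \eqref{eq:onesided},
\[
\Pr[\phi_w>2^i]\leq q_i+P_i.
\]
Since $v\in A_{i+1}$, we also have $\Pr[\phi_v=2^{i+1}]>q_{i+1}$. Hence
\[
\Pr[\phi_v-\phi_w\geq2^i]>q_{i+1}-q_i-P_i=P_i.
\]
Together with \eqref{eq:close}, this contradicts Theorem~\ref{thm:cut}, and the claim is proved.

No vertex catches fire after time $n-1$, and $s_L\geq n$. So every vertex of $A_L$ is saved.
\end{proof}

For a constant schedule we have $g(4t)=4ft$, and for $t\leq n$ the other factors in \eqref{eq:budget} are at most $(2/\varepsilon)(\log_28n)^3\beta(n)$. So the constant schedule
\begin{equation}\label{eq:constant}
f'=\Bigl\lceil\frac8\varepsilon\,(\log_28n)^3\beta(n)\,f\Bigr\rceil
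\end{equation}
satisfies \eqref{eq:budget}. This gives our two approximation results.

\begin{corollary}\label{cor:budget}
There is a deterministic polynomial-time algorithm that, given an undirected graph on $n$ vertices, an outbreak $S$, and a set $\Gamma$ disjoint from $S$, finds a strategy that saves $\Gamma$ using at most $\exp(O(\sqrt{\log n\log\log n}))$ times the minimum number of firefighters per time step.
\end{corollary}

\begin{proof}
Use linear programming to find the least integer $f\in\{0,\ldots,n\}$ for which the constant schedule $f$ has a fractional strategy with horizon $n$ and with $\Pr[B_v=\infty]=1$ for all $v\in\Gamma$. An optimal strategy gives such a fractional strategy, so $f$ is at most the true minimum. Apply Theorem~\ref{thm:main} with $\varepsilon=1$ and the schedule \eqref{eq:constant}.
\end{proof}

\begin{corollary}\label{cor:burnt}
Let $0<\varepsilon\leq1$ be rational, and let $b$ be the minimum number of burnt vertices attainable with $f$ firefighters per time step. We can find in polynomial time a strategy that lets at most $(1+\varepsilon)b$ vertices burn and uses at most $\varepsilon^{-1}\exp(O(\sqrt{\log n\log\log n}))\,f$ firefighters per time step.
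\end{corollary}

\begin{proof}
Find a fractional strategy with horizon $n$ for the constant schedule $f$ that minimizes $\sum_v\Pr[B_v<\infty]$. The minimum is at most $b$. Apply Theorem~\ref{thm:main} with $\varepsilon/2$ in place of $\varepsilon$. Every vertex that burns has $\Pr[B_v<\infty]>1-\varepsilon/2$, so at most $b/(1-\varepsilon/2)\leq(1+\varepsilon)b$ vertices burn.
\end{proof}

The same proof applies when the vertices have nonnegative values and we minimize the total value burnt.

\section{Infinite Graphs}\label{sec:infinite}

Let $G$ be an infinite, connected, locally finite graph with a fixed vertex $o$, and let $V_r$ be the set of vertices within distance $r$ of $o$. We say that $G$ has \emph{polynomial growth} if $|V_r|\leq r^{O(1)}$ for $r\geq2$. On such a graph the loss in Theorem~\ref{thm:main} is eventually smaller than any power of $t$.

\begin{definition}
A schedule \emph{fractionally contains} a finite outbreak $S$ if for some $T\geq1$ it has a fractional strategy with horizon $T$, on the subgraph induced by the vertices within distance $T$ of $S$, in which every vertex at distance exactly $T$ has $\Pr[B_v=\infty]=1$.

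The \emph{containment exponent} $a(G)$ is the infimum of the numbers $a\geq0$ such that, for some $c>0$, the schedule $\lceil ct^a\rceil$ contains every finite outbreak. The \emph{fractional containment exponent} $a^*(G)$ is defined in the same way using fractional containment.
\end{definition}

The constant $c$ may not depend on the outbreak. For the grid of dimension $d\geq2$, the containment exponent is $d-2$~\cite{DMT,ABK}. For a given outbreak and a given $T$, fractional containment is the feasibility of a finite linear program.

\begin{theorem}\label{thm:exponent}
If $G$ has polynomial growth, then $a(G)=a^*(G)$.
\end{theorem}

\begin{proof}
A strategy that contains an outbreak also contains it fractionally, with any $T$ larger than the last burning time. So $a^*(G)\leq a(G)$.

Conversely, suppose that the schedule $\lceil ct^a\rceil$ fractionally contains every finite outbreak, and fix $\eta>0$. Its total satisfies $g(t)=O(t^{a+1})$. Let $S$ be a finite outbreak, and choose $r\geq1$ with $S\subseteq V_r$. We work with the larger outbreak $S'=V_{2r}$. Take a fractional strategy that contains $S'$, defined on the finite graph $G'$ induced by the vertices within distance $T$ of $S'$.

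For this outbreak, $N(2t)\leq|V_{2r+2t}|$ is bounded by a fixed polynomial in $r+t$. So when $\varepsilon=1$, the right side of \eqref{eq:budget} is at most $c_1(r+t)^{a+1+\eta}$, where $c_1$ does not depend on $r$. Choose $c_2$, also independent of $r$, so that the schedule $f_0(t)=\lceil c_2t^{a+\eta}\rceil$ has total $g_0(t)\geq c_1t^{a+1+\eta}$. Define a schedule $f'$ by $f'(1)=g_0(r+1)$ and $f'(t)=f_0(r+t)$ for $t\geq2$. Its total is $g_0(r+t)$, which satisfies \eqref{eq:budget}. Theorem~\ref{thm:main} gives a strategy against $S'$ in $G'$, with schedule $f'$, that saves every vertex at distance $T$ from $S'$.

We now play against $S$ in $G$ with the schedule $f_0$. In time steps $1,\ldots,r+1$ we defend the vertices that the strategy defends in its first time step. This is legal, since they lie outside $S'$ and everything burnt by time $r$ lies in $S'$. From then on we follow the strategy with a delay of $r$ time steps. By induction on $t$, the set burnt at time $r+t$ is contained in the set burnt at time $t$ in the game against $S'$. In particular all our moves are legal, and the fire never reaches distance $T$ from $S'$.

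Thus $f_0$ contains every finite outbreak, and $a(G)\leq a+\eta$. The theorem follows since $\eta$ was arbitrary.
\end{proof}

Consequently, on graphs of polynomial growth, linear programming duality is a complete method for proving lower bounds on the exponent. If $0\leq a<a(G)$, then for every $c>0$ there is an outbreak for which the programs with schedule $\lceil ct^a\rceil$ are infeasible for all $T$. Farkas' lemma certifies each of these by a linear combination of the constraints in Definition~\ref{def:fractional} and the boundary conditions.

\section{Future Work}

We have not determined the best possible approximation ratio. Our relaxation must lose a logarithmic factor, for the same reason as in the layered examples of~\cite{ACHS,CC}. Take a root followed by layers $1,\ldots,T$, with consecutive layers completely joined and with $mt$ vertices in layer $t$, where $m=\lfloor\ln T\rfloor$. Saving the last layer takes $m$ firefighters per time step. But defending all of layer $t$ at time $t$, for a random $t$ chosen with probability proportional to $1/t$, is a fractional strategy with one firefighter per time step. Our upper bound is larger because each application of Lemma~\ref{lem:thin} loses a few logarithmic factors. We expect that these losses need not multiply.

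\begin{conjecture}
Corollary~\ref{cor:budget} holds with a ratio that is polylogarithmic in $n$.
\end{conjecture}

Our argument uses the symmetry of the pseudometrics in Lemma~\ref{lem:balls}, so it does not apply to directed graphs. Does the directed problem also have an $n^{o(1)}$-approximation?

Finally, can the growth assumption in Theorem~\ref{thm:exponent} be dropped? It would also be interesting to know whether a graph of polynomial growth in which a constant number of firefighters fractionally contains every finite outbreak always has a constant schedule that contains them all.

\end{document}
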